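\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\norm}[1]{\Vert#1\Vert}

\title[Half-crystals and heterojunctions]{On the spectrum of half-crystals and heterojunctions in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Schr\"odinger and Helmholtz operators in $\R^3$ describing a smooth periodic crystal that fills a half-space. On the other side is vacuum, and in between lies an arbitrary bounded layer which is periodic along the surface. States bound to the surface are expected to travel along it. We first show that there is no singular continuous spectrum. We then show that no surface band is flat, provided the planar average of the crystal is not identically equal to the vacuum value. The spectrum is then purely absolutely continuous, with no assumption of symmetry, smallness or a spectral gap. The same holds for a junction of two crystals with different mean values, if each has a mirror plane parallel to the interface or a twofold axis normal to it.
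\end{abstract}

\maketitle

\section{Introduction}

It has been known since the work of Tamm \cite{Tamm} that cutting a crystal along a plane can create states which decay both into the crystal and into the vacuum. Similar states occur at the junction of two semiconductors and at the boundary of a photonic crystal. Their energies depend on the quasi-momentum parallel to the surface and form the surface bands. If such a band were exactly flat, its states would combine to a square integrable eigenfunction, and a wave could remain for ever at one place on a perfectly periodic surface. This does happen in tight-binding models.

The corresponding continuum model is the operator
$$L=\eps^{-1}(-\Delta+V)$$
in $\R^3$. The coefficients are periodic in $x\in\R^2$, and they agree with those of two different media for large positive and large negative values of the third variable $y$. The choice $\eps=1$ gives the Schr\"odinger operator, and $V=0$ the Helmholtz operator.

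For a fully periodic medium the spectrum is absolutely continuous by the theorem of Thomas \cite{Thomas}. Davies and Simon \cite{DS} developed the scattering theory of half-crystals and separated the surface states from the scattering states; see \cite[Section 9.4]{Kuchment} for a survey of partially periodic problems. For a periodic layer with vacuum on both sides, absolute continuity was proved by Filonov and Klopp \cite{FK}; for later work on such layers see \cite{BDMY} and its references. Hoang and Radosz \cite{HR} excluded eigenvalues for a line defect in the plane with the same crystal on both sides. Dohnal and Lochmann \cite{DL} recently found a special class of interfaces which carry no interface states at all. As far as we know, the spectral type of a general half-crystal has remained undetermined.

Here we ask whether a surface band of a three-dimensional crystal can be flat. We prove that it cannot if the crystal is smooth and its average over the planes $y=\mathrm{const}$ is not identically equal to the vacuum value, and that the spectrum is then purely absolutely continuous (Theorem \ref{main}). The condition holds for every solid whose mean potential lies below the vacuum level, and for every dielectric crystal in air. The lattice, the lattice plane and the surface layer are arbitrary, and energies inside the bulk bands are included. We also treat junctions of two different crystals, under a symmetry assumption.

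Our starting point is an idea of Brown, Hoang, Plum and Wood \cite{BHPW}. They reduce the eigenvalue problem to a compact equation on the defect, and continue this equation around a band edge by deforming the integral over the transversal quasi-momentum and adding residues. In \cite{HR} such a continuation is made in the longitudinal quasi-momentum, and the proof ends with a Neumann series. That ending is not available for two different media, since the continued radiation conditions on the two sides need not fit together. We continue along \emph{closed} paths instead. In three dimensions the thresholds of the vacuum are unbounded complex curves. Far out on such a curve the crystal is close to its planar average, and there we find a loop which reverses a single vacuum mode and leaves the crystal unaffected. Back at real quasi-momentum, this contradicts Green's formula.

Resonance analysis at large complex quasi-momentum goes back to Kn\"orrer and Trubowitz \cite{KT}. Liu \cite{Liu} follows eigenvalues along imaginary rays by attaching lattice labels to them, and we do the same with Floquet exponents. Our last step adapts Arnold's lemma on coordinate Lagrangian planes \cite[\S41]{Arnold}.

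Section \ref{formulation} states the assumptions. Section \ref{exponents} sets up the contour integrals and their continuation, and section \ref{sc} excludes singular continuous spectrum. Section \ref{large} contains the analysis at large quasi-momenta. In section \ref{flat} we exclude flat bands and prove the main result.

\section{Formulation of the problem}\label{formulation}

Points of $\R^3$ are written $(x,y)\in\R^2\times\R$, and vectors of $\C^3$ as $a=(a',a_3)$. The product $a\cdot b$ is bilinear, and $a^2=a\cdot a$.

Let $\Gamma'$ be a lattice in $\R^2\times\{0\}$. Let $\eps,V\in L^\infty(\R^3)$ be real and $\Gamma'$-periodic, with $\inf\eps>0$. We assume that for some $R>0$
$$(\eps,V)=(\eps_\pm,V_\pm)\quad\hbox{for }\pm y>R.$$
Here $\eps_\pm,V_\pm\in C^\infty(\R^3)$ are periodic with respect to lattices $\Gamma_\pm=\Gamma'\oplus\Z v_\pm$, with $v_{\pm,3}>0$. We call $(\eps_\pm,V_\pm)$ the two crystals.

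A crystal is called \emph{symmetric} if, for some $b\in\R^3$, it is invariant under one of the maps
$$(x,y)\mapsto(x,-y)+b,\qquad (x,y)\mapsto(-x,y)+b.$$
This covers mirror and glide planes, and twofold rotation and screw axes. A symmetric crystal has the period $(0,0,2v_3)$, so we may and do take $v$ vertical for it. We are interested in two cases.
\begin{itemize}
\item[(H)] \emph{Half-crystal:} $\eps_-$ and $V_-$ are constant, and the other crystal is arbitrary.
\item[(J)] \emph{Junction:} both crystals are symmetric.
\end{itemize}
Note that a constant medium is a symmetric crystal.

The operator $L$, with domain $H^2(\R^3)$, is self-adjoint in the $L^2$-space with weight $\eps$. It is the direct integral \cite{RS} of the operators
$$L(k)=\eps^{-1}(-\Delta_k+V),\qquad -\Delta_k=(-i\nabla_x+k)^2-\partial_y^2,$$
on the cylinder $\Omega=\R^3/\Gamma'$. With $q=V-\la\eps$ and $q_\pm=V_\pm-\la\eps_\pm$, the eigenvalue equation for $L(k)$ is
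\begin{equation}\label{eq}
(-\Delta_k+q)u=0\quad\hbox{on }\Omega.
\end{equation}
Let $K(\la)$ be the set of $k\in\R^2$ for which $\la$ is an eigenvalue of $L(k)$. If $\la$ is an eigenvalue of $L$, then $K(\la)$ is not a null set.

We write $\bar f(y)$ for the mean of $f(\cdot,y)$ over $\R^2/\Gamma'$, and introduce the Hill operators
$$\cH_\pm=-\frac{d^2}{dy^2}+\bar q_\pm(y)\quad\hbox{in }L^2(\R).$$
We call $\la\in\R$ \emph{exceptional} if $\sigma(\cH_+)=\sigma(\cH_-)$.

\begin{lemma}\label{exc}
If $\la$ is exceptional, then $q_+$ and $q_-$ have the same mean value. In case (H) we even have $\bar q_+\equiv q_-$.
\end{lemma}

\begin{proof}
The Lyapunov exponents $l_\pm(E)$ of $\cH_\pm$ are continuous on $\C$, vanish on the common spectrum and are harmonic off it. They equal $|\Im\sqrt E|+O(1)$. Hence $|l_+-l_-|$ is bounded and subharmonic, and so it vanishes. The mean value $\langle q_\pm\rangle$ is read off from $l_\pm(-t^2)=t+\langle q_\pm\rangle/(2t)+o(1/t)$ as $t\to\infty$. In case (H) the spectrum has no gaps, so $\bar q_+$ is constant by Borg's theorem \cite{Borg}.
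\end{proof}

\section{Floquet exponents and Green operators}\label{exponents}

Except in section \ref{sc}, $\la$ is a fixed real number. We omit the index $\pm$ in statements which apply to either crystal.

Let $\Lambda=\{a:a\cdot\Gamma\subset2\pi\Z\}$. Its elements are called \emph{sites}. The vertical ones are the multiples of $(0,0,\varpi)$, where $\varpi=2\pi/v_3$. The horizontal parts $a'$ form the dual lattice $\Lambda'$ of $\Gamma'$. For $\ka=(k,\xi)\in\C^3$ let $H(\ka)$ be the operator $(-i\nabla+\ka)^2+q_\pm$ on $\R^3/\Gamma$. If $\hat q(c)$ are the Fourier coefficients of $q_\pm$, it acts in $\ell^2(\Lambda)$ by
$$(H(\ka)\psi)(a)=f_a(\ka)\psi(a)+\sum_c\hat q(c)\psi(a-c),\qquad f_a(\ka)=(\ka+a)^2.$$
The set $F$ where $H(\ka)$ is not invertible is $\Lambda$-periodic and is locally the zero set of a holomorphic function \cite{Kuchment}. The \emph{exponents} at $k$ are the $\xi\in\C/\varpi\Z$ with $(k,\xi)\in F$.

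For a symmetric crystal, $H(k,-\xi)$ turns into $H(k,\xi)$ or its transpose after the substitution $a\mapsto(a',-a_3)$ and conjugation by a diagonal unitary. The exponents then come in pairs $\pm\xi$.

We call $k\in\C^2$ a \emph{Thomas point} if
$$\inf\{|(k+a')^2+t^2|:a'\in\Lambda',\ t\in\R\}>\norm q_\infty.$$
These points form an open set, which contains $\pi w/|w|^2+i\tau w$ for $0\neq w\in\Gamma'$ and large $\tau$. At a Thomas point there are no real exponents, and \eqref{eq} has no non-trivial solution in $H^2(\Omega)$.

In particular, $F$ contains neither of the planes $\xi=0$ and $\xi=\varpi/2$. By the Weierstrass preparation theorem there is therefore a countable union $\cZ\subset\C^2$ of local analytic curves such that the following holds for both crystals. For $k\notin\cZ$ the exponents form a discrete set, none of them equals its negative, and near each of them $F$ is the graph of a holomorphic function of $k$. Only countably many complex lines meet $\cZ$ in an uncountable set, and we add these lines to $\cZ$. Points outside $\cZ$ are called \emph{generic}. Almost every real point is generic. A complex line through a generic point contains only countably many non-generic points.

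Let $S$ be a set of exponents at a generic point $k$. An exponent $\xi$ is \emph{misplaced} if $\xi\in S$ and $\Im\xi<0$, or if $\xi\notin S$ and $\Im\xi>0$. We call $S$ a \emph{selection} if only finitely many exponents are misplaced. Choose $\rho>0$ so that these lie in $|\Im\xi|<\rho$ and no exponent has $|\Im\xi|=\rho$. Let the contour $\mathcal C$ consist of $[0,\varpi]+i\rho$ and of small positively oriented circles around the elements of $S$ below this line. For compactly supported $g\in L^2(\Omega)$ put
\begin{equation}\label{green}
Gg=\frac1\varpi\int_{\mathcal C}e^{i\xi y}H(k,\xi)^{-1}U_\xi g\,d\xi,\qquad
U_\xi g=\sum_{j\in\Z}(e^{-i\xi y}g)(\cdot+jv).
\end{equation}
The integrand is $\varpi$-periodic and meromorphic in $\xi$, so $G$ depends only on $k$ and $S$. We have $Gg\in H^2_{\rm loc}(\Omega)$ and $(-\Delta_k+q_\pm)Gg=g$. If no exponent is real or misplaced, then $\mathcal C$ can be replaced by $[0,\varpi]$, and $G$ is the inverse of $-\Delta_k+q_\pm$ in $L^2(\Omega)$.

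Take smooth functions $\chi_\pm(y)$ with $\chi_++\chi_-=1$ and $\chi_\pm=1$ for $\pm y\geq R$. Then
\begin{equation}\label{cut}
(-\Delta_k+q_\pm)(\chi_\pm u)=\chi_\pm(-\Delta_k+q)u-B_\pm u,
\end{equation}
where $B_\pm u=\chi_\pm(q-q_\pm)u+2\chi_\pm'\partial_yu+\chi_\pm''u$ is supported in $|y|\leq R$. Let $\Omega_0$ be the part of $\Omega$ where $|y|<R+1$. Given selections $S_\pm$ for the two crystals, we define
$$\cA:H^1(\Omega_0)\to H^1(\Omega_0)^2,\qquad
\cA u=(\chi_+u+G_+B_+u,\ \chi_-u+G_-B_-u).$$

\begin{lemma}\label{fred}
\begin{enumerate}
\item Every $u\in\ker\cA$ extends to a solution of \eqref{eq} which equals $-G_\pm B_\pm u$ for $\pm y>R$.
\item $\cA$ has finite-dimensional kernel and closed range. Keep the contours fixed, and let $k$, or $(k,\la)$, vary in a complex ball on which they meet no exponent. Then the set where $\cA$ is not injective is an analytic subset of the ball. Near every other point $\cA$ has a holomorphic left inverse.
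\end{enumerate}
\end{lemma}

\begin{proof}
(1) Adding the two components of $\cA u=0$ shows that $u\in H^2(\Omega_0)$. By \eqref{cut} we get $\chi_\pm(-\Delta_k+q)u=0$ in $\Omega_0$. The stated formula holds for $R<\pm y<R+1$ and provides the extension.

(2) The sum of the two components is the identity plus a compact operator. This gives the first claim. Clearly $\cA$ is holomorphic. Let $P$ be the orthogonal projection onto its range at a given point. Nearby, $P\cA$ maps onto this range, so its kernel has a holomorphic basis $u_1,\dots,u_n$. Injectivity fails exactly when the $\cA u_j$ are linearly dependent, which is an analytic condition. If $J$ is a left inverse at one point, then $(J\cA)^{-1}J$ is one nearby.
\end{proof}

Near a generic point the exponents in $|\Im\xi|<\rho$ are finitely many disjoint holomorphic branches. We \emph{continue} a selection by keeping membership in $S$ constant along these branches, with no misplaced exponents outside the strip. This amounts to keeping $\mathcal C$ fixed. We only continue along paths of generic points, and we use two facts which follow directly from the definition. The continuation exists as long as the misplaced exponents stay bounded. Also, a misplaced exponent can be followed backwards, remaining misplaced, until it becomes real or the initial point is reached.

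We call $(k,S_+,S_-)$ \emph{flat} if, with fixed contours, $\cA$ is non-injective on a complex neighborhood of $k$. By Lemma \ref{fred}, flatness is preserved under continuation.

\begin{lemma}\label{start}
For almost every $k\in K(\la)$, the triple $(k,S_+,S_-)$ is flat for all selections $S_\pm$ without misplaced exponents.
\end{lemma}

\begin{proof}
Let $k\in K(\la)$ be generic and let $u$ be an eigenfunction. By \eqref{cut},
$$U_\xi(\chi_\pm u)=-H_\pm(k,\xi)^{-1}U_\xi B_\pm u$$
for almost all real $\xi$. The left side is square integrable in $\xi$. As in \cite{HR}, it follows that the meromorphic right side has no real poles. Hence $G_\pm B_\pm u=-\chi_\pm u$, whichever real exponents are selected. So $u|_{\Omega_0}$ is a non-zero element of $\ker\cA$.

The contours can be taken from a fixed countable family. Consider two such contours and a ball with rational center and radius on which they meet no exponent. By Lemma \ref{fred}, the set where $\cA$ is not injective either fills the ball or meets $\R^2$ in a null set. It remains to discard these countably many null sets.
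\end{proof}

The next result shows that selections can be continued almost everywhere, at polynomial cost. For a finite list of selections at the same point, let $m$ be the sum of $|\Im\xi|$ over all selections in the list and all their misplaced exponents.

\begin{prop}\label{soft}
Fix a finite list of selections at a generic point $k^0$, and $0\neq w\in\C^2$. If $k^0+zw$ is generic, let $m_*(z)\in[0,\infty]$ be the infimum of $m$ over all continuations of the list to this point along paths in $k^0+\C w$. Then for large $T$
$$\int_{|z|<T}m_*(z)\,d^2z\leq CT^5\log T.$$
\end{prop}

\begin{proof}
The $z$ for which the exponents of one of the crystals are not discrete form a closed discrete set $Z_0$. Let $z_0\notin Z_0$, and take any $\rho$ such that no exponent at $z_0$ has $|\Im\xi|=\rho$. Over a small punctured disc around $z_0$, the exponents in $|\Im\xi|<\rho$ form a finite unramified covering, and they have limits at $z_0$. A list with $m<\rho$ is determined by subsets of these exponents. Such lists of subsets form another finite covering, and those obtained by continuation fill a union of its components. On each component $m$ is continuous and has a limit at $z_0$. As $\rho$ can be arbitrarily large, $m_*$ extends to a continuous function $\C\setminus Z_0\to[0,\infty]$. Also $m_*(0)<\infty$.

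Let $|z|<2T$ and $|\xi|<2\varpi$. For a large constant $C'$, the restriction of $H(k^0+zw,\xi)$ to the sites $|a|>C'T$ is invertible. Its Schur complement is a holomorphic matrix of size $O(T^3)$ and norm $O(T^2)$. The determinant $D(z,\xi)$ of this matrix vanishes exactly at the exponents. Let $N(z)$ be the sum of the subharmonic functions
$$\frac1{2\pi}\int_{-\varpi}^{\varpi}\log|D(z,t)|\,dt,$$
one for each selection in the list. Then $N\leq CT^3\log T$. The inverse of the Schur complement is a block of $H^{-1}$, and $\log^+\norm{H(k^0,t)^{-1}}$ is integrable over $[-\varpi,\varpi]$. Therefore $N(0)\geq-CT^3$.

We claim that $N-m$ is subharmonic on each sheet of the covering, near any given point $z_1$. Branches which are non-real at $z_1$ contribute harmonic functions to $m$. Let $\xi_j(z)$ be the other branches of a given crystal, with $|\xi_j(z_1)|\leq\varpi/2$. Each contributes the positive or the negative part of $\Im\xi_j$. The function
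$$\Phi(\xi)=\frac1{2\pi}\int_{-\varpi}^\varpi\log|t-\xi|\,dt$$
has the same Laplacian near $(-\varpi,\varpi)$ as $(\Im\xi)_\pm$, namely length measure on the real axis. Since $D/\prod_j(\xi-\xi_j(z))$ is holomorphic, the corresponding term of $N$ is $\sum_j\Phi(\xi_j(z))$ plus a subharmonic function. This proves the claim.

Apart from isolated points, $N-m_*$ is thus locally a maximum of finitely many subharmonic functions wherever $m_*$ is finite. It is upper semicontinuous and bounded above, so it extends subharmonically to $|z|<2T$. The sub-mean value inequality at $0$ gives the result.
\end{proof}

\section{Absence of singular continuous spectrum}\label{sc}

In this section $\la$ varies, and neither (H) nor (J) is assumed. The passage from the fibers to $L$ follows \cite{FK}.

\begin{theorem}\label{nosc}
The operator $L$ has no singular continuous spectrum.
\end{theorem}

\begin{proof}
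Call a set of real points $(k,\la)$ \emph{thin} if it is covered by the zero sets of countably many non-zero real-analytic functions on balls. For real $k$ and non-real $\la$ there are no real exponents. By the preparation theorem, the following then holds for real $(k_1,\la_1)$ outside a thin set. There are finitely many real exponents, and each continues to a single holomorphic function $\xi_j(k,\la)$.

For nearby $(k,\la)$ with $k$ real and $\Im\la>0$, the sign of $\Im\xi_j$ is constant. We indent the real contour on the opposite side of $\xi_j(k_1,\la_1)$. Then \eqref{green} continues the inverses $G_\pm$ of $-\Delta_k+q_\pm$ holomorphically to a ball around $(k_1,\la_1)$.

For real $k$ and $\Im\la>0$ the operator $\cA$ is injective, since an element of its kernel would extend to an eigenfunction of $L(k)$. By Lemma \ref{fred}, $\cA$ has holomorphic left inverses near all real points outside a thin set $\Sigma$. If $g$ has compact support, then $u=(L(k)-\la)^{-1}g$ satisfies
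$$\chi_\pm u+G_\pm B_\pm u=G_\pm(\chi_\pm\eps g)\quad\hbox{on }\Omega.$$
These identities continue $u$ analytically across every $\la$ with $(k,\la)\notin\Sigma$, first on $\Omega_0$ and then on any bounded set. Hence the singular part of $L(k)$ is carried by $\{\la:(k,\la)\in\Sigma\}$.

A thin set lies in countably many real-analytic surfaces. By Sard's theorem, after removing a null set of $k$ we can cover $\Sigma$ by the graphs of countably many real-analytic functions $\la_j$ defined on discs. Let $X\subset\R$ be a Borel null set which contains none of the values of the constant $\la_j$. Then every $\la_j^{-1}(X)$ is a null set. So the spectral projection of $L(k)$ for $X$ vanishes for almost all $k$, and that of $L$ vanishes too. The singular part of $L$ is therefore carried by a countable set.
\end{proof}

\section{Exponents at large complex quasi-momenta}\label{large}

Let $T$ run through large powers of $2$, and put
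$$r=T^{1/100},\qquad M=1+\max_\pm\sum_c|\hat q(c)|,\qquad\beta=\Im\ka,\qquad s=\Im\xi.$$
Constants do not depend on $T$. A site $a$ is \emph{resonant} if $|f_a(\ka)|\leq2M$. We often use
\begin{equation}\label{diff}
f_{a+c}-f_a=2(\ka+a)\cdot c+|c|^2,\qquad\Im(f_{a+c}-f_a)=2\beta\cdot c.
\end{equation}

\subsection{Localization of the Bloch functions}

Call $c\in\Lambda_\pm$ \emph{short} if $0<|c|\leq10r$. In each plane spanned by two short vectors of the same lattice choose a horizontal unit vector. These vectors form a set $\mathcal E_T\subset\R^2$ with $O(r^6)$ elements. Put
$$\mathcal D_T=\{k:\ |k|\leq10T,\ |\Im k|\geq T/2,\ |e\cdot\Im k|\geq Tr^{-7}\hbox{ for all }e\in\mathcal E_T\}.$$

\begin{lemma}\label{parallel}
Let $k\in\mathcal D_T$ and $\xi\in\C$.
\begin{enumerate}
\item All short $c\in\Lambda$ with $|\beta\cdot c|\leq Tr^{-9}$ are parallel.
\item For $1\leq A\leq T^{1/2}$, a ball of radius $5r$ contains at most $C\sqrt A$ sites with $|f_a|\leq A$.
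\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise some $e\in\mathcal E_T$ is a combination of two such vectors, with coefficients $O(r)$. Then $|e\cdot\Im k|\leq CTr^{-8}$, a contradiction.

(2) By \eqref{diff} and (1) these sites lie on a line $a+\Z c$. Now $f_{a+jc}$ is a quadratic polynomial in $j$ with leading coefficient $|c|^2$. So $j$ lies within $\sqrt A/|c|$ of one of its roots.
\end{proof}

\begin{prop}\label{local}
There is a family $\mathcal B_T$ of at most $T^{141}$ closed balls of radius $2T^{-50}$ in $\C^2$ with the following property. Let $k\in\mathcal D_T$ lie outside these balls, and let $\xi$ be an exponent with $|s|\leq T^5$. Then there is a ball of radius $r$ outside which all unit vectors of $\ker H(\ka)$ and of $\ker H(\ka)^\top$ have norm $O(T^{-\infty})$.
\end{prop}

\begin{proof}
We may assume $|\Re\xi|\leq\varpi$. Resonant sites then satisfy $|a|\leq2T^5$. Put $\ell=r^{1/2}$ and $\delta=T^{-50}$. Let $H_a(\ka)$ be the restriction of $H(\ka)$ to the box of sites $|b-a|\leq\ell$. Call a resonant site $a$ \emph{active} if $H_a(\ka)$ has a singular value less than $T^{-N}$. The constant $N$ is fixed below.

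(1) \emph{The balls.} Let $Y\subset\C^3$ be the union of the one-dimensional irreducible components of the sets $\{\det H_a=\det H_{\tilde a}=0\}$, for $|a|,|\tilde a|\leq2T^5$ and both crystals. By B\'ezout's inequality, $Y$ has degree $O(T^{30}r^3)$. The area of an algebraic curve of degree $n$ in a ball of radius $t$ is at most $n\pi t^2$, and it is at least $\pi t^2$ if the center lies on the curve \cite{Chirka}. So a maximal $\delta$-separated subset of $Y\cap\{|\ka|\leq3T^5\}$ has at most $T^{141}$ points. We take their projections to $\C^2$ as the centers of $\mathcal B_T$. Our assumption then gives $\operatorname{dist}(\ka,Y)\geq\delta$.

(2) \emph{Active sites are less than $r/2$ apart.} Suppose that $a$ and $\tilde a=a+c$ are active and $|c|\geq r/2$. Put $p=\ka+a$. By \eqref{diff}, $|p\cdot c|\leq|c|^2$, and the component $\beta^\perp$ of $\beta$ orthogonal to $c$ has length at least $T/3$. Since $\Im(p\cdot\beta^\perp)=|\beta^\perp|^2$, the vectors
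$$n_1=\frac{\beta^\perp}{2p\cdot\beta^\perp},\qquad n_2=\frac{c-2(p\cdot c)n_1}{2|c|^2}$$
are $O(1/r)$. Put $\ka(u)=\ka+u_1n_1+(u_2-u_1)n_2$. For bounded $u\in\C^2$ we find
$$f_b(\ka(u))=f_b(\ka)+u_j+O(\ell/r),$$
with $j=1$ in the box of $a$ and $j=2$ in the box of $\tilde a$.

By Lemma \ref{parallel}(2), for a large constant $A$ there is $\varrho\in[1,A/4]$ which differs by at least $2M+1$ from all values $|f_b(\ka)|$ in the two boxes. For $|u_1|,|u_2|<2\varrho$, form the Schur complements of $H_a(\ka(u))$ and $H_{\tilde a}(\ka(u))$ onto the sites with $|f_b(\ka)|\leq A$. These are holomorphic matrices of bounded size and norm. Let $d_1(u),d_2(u)$ be their determinants, and $d=(d_1,d_2)$. The inverses of the two box matrices have norm at most $C/|d_j|$, so $|d(0)|\leq CT^{-N}$. If $|u_j|=\varrho$, then $|f_b|\geq2M$ throughout the $j$-th box. The inverse then has norm at most $1$, and so $|d_j(u)|\geq1$.

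It follows that $d$ maps $\{|u_1|,|u_2|<\varrho,\ |d(u)|<1\}$ properly onto the unit ball of $\C^2$. It is a branched covering. Its degree $n$ is bounded, because $\int|\det d'|^2$ is bounded. For a linear form $\phi$ of norm one, the function $w\mapsto\prod_{d(u)=w}\phi(u)$, with multiplicities, is bounded and holomorphic in the unit ball. It vanishes at $w=d(0)$. Hence the zeros $u^1,\dots,u^n$ of $d$ satisfy $\prod_i|\phi(u^i)|\leq CT^{-N}$. We can choose $\phi$ with $|\phi(u^i)|\geq|u^i|/C$ for all $i$. Then $|u^i|\leq CT^{-N/n}$ for some $i$.

The point $\ka(u^i)$ is isolated in the intersection of $\{\det H_a=\det H_{\tilde a}=0\}$ with a complex plane. No two-dimensional component can pass through it, so it lies on $Y$. For a large enough $N$ this contradicts (1).

(3) \emph{Localization.} Let $\psi$ be a unit vector in $\ker H(\ka)$. The transpose has the same active sites and is treated in the same way. Let $\nu_j$ be the norm of $\psi$ on the sites at distance more than $j\ell^{1/4}$ from all resonant sites. As $\hat q$ decays rapidly, the equation gives $\nu_{j+1}\leq\nu_j/2+O(T^{-\infty})$. So $\psi$ is $O(T^{-\infty})$ outside the $\sqrt\ell$-neighborhood of the resonant sites.

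Let $a$ be resonant. By Lemma \ref{parallel}(2) there is $\ell'\in[\ell/2,\ell]$ such that no resonant site lies within $2\sqrt\ell$ of the sphere $|b-a|=\ell'$. Let $P$ be the restriction to $|b-a|\leq\ell'$. Then $HP\psi=[H,P]\psi=O(T^{-\infty})$. If $a$ is not active, this gives $P\psi=O(T^{-\infty})$. There are only polynomially many resonant sites. Thus $\psi$ is $O(T^{-\infty})$ outside the $\sqrt\ell$-neighborhood of the active sites, and (2) completes the proof.
\end{proof}

Points of $\mathcal D_T$ outside the balls $\mathcal B_T$ are called \emph{$T$-admissible}. A \emph{peak} at $\ka\in F$ is a site where $|\psi|$ is maximal, for some non-zero $\psi$ in $\ker H(\ka)$ or $\ker H(\ka)^\top$.

\begin{lemma}\label{peaks}
\begin{enumerate}
\item Every peak satisfies $|f_a|\leq M$. The peaks at points of $F$ sufficiently close to $\ka$ are peaks at $\ka$.
\item If $k$ is $T$-admissible and $|s|\leq T^5$, all peaks lie in the ball of Proposition \ref{local}.
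\item If moreover $|s|\leq T^{9/10}$ and $a$ is a peak, then $|f_{a+c}|\geq T^{9/10}$ for all short non-vertical $c$. In particular, all peaks have the same horizontal part $a'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound in (1) follows from the equation at the site $a$. The second statement holds because normalized kernel vectors at a convergent sequence of points have a convergent subsequence. For (2), note that a unit kernel vector has $\max|\psi|\geq r^{-3/2}/C$. In (3) the vector $(0,0,\varpi)$ satisfies the hypothesis of Lemma \ref{parallel}(1). Hence $|\beta\cdot c|>Tr^{-9}$, and we apply \eqref{diff}.
\end{proof}

In the situation of (3) we call $a'$ the \emph{label} of the exponent. By (1) it is constant along continuous families. For a symmetric crystal, $\xi$ and $-\xi$ have the same label. We also note that for every resonant site $a$
\begin{equation}\label{free}
\Big|\,|s|-\big|\Im\sqrt{-(k+a')^2}\big|\,\Big|\leq\sqrt{2M}.
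\end{equation}

\subsection{Motion of the exponents along a ray}

For $k\in\C^2$ write $k^\sharp=k_1+ik_2$ and $k^\flat=k_1-ik_2$, so that $k^2=k^\sharp k^\flat$. For $k_0\in\R^2$ and an angle $\theta$ consider the ray
$$k(\tau)=k_0+\tau\zeta\quad(\tau>0),\qquad\zeta=e^{i\theta}(1,i)=\nu+i\omega.$$
The real vectors $\nu,\omega$ are orthonormal, and $\zeta^2=0$. The coordinate $k^\sharp$ is constant on the ray, and $k^\flat$ is constant on the complex line $\Pi_T=k(T)+\C\bar\zeta$, where $\bar\zeta=\nu-i\omega$.

\begin{lemma}\label{rays}
For almost all $(k_0,\theta)$ the ray consists of generic points, and for all large $T$:
\begin{itemize}
\item[(a)] $|e\cdot\omega|\geq2r^{-7}$ for all $e\in\mathcal E_T$;
\item[(b)] the segments $k([T,2T])$ and $k(T)+[0,1]\bar\zeta$ are $T$-admissible;
\item[(c)] $\Pi_T$ meets at most $T^{42}$ of the balls $\mathcal B_T$;
\item[(d)] $|(k(T)+b')^\flat|\geq T^{-1/10}$ for all $b'\in\Lambda'$.
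\end{itemize}
\end{lemma}

\begin{proof}
For generic $k_0$, only countably many of the rays meet $\cZ$. Now let $k_0$ range over a bounded set, and put $\delta=T^{-50}$. Conditions (a) and (d) fail on sets of measure $O(r^{-1})$ and $O(T^{-1/5})$. If one of the segments meets a given ball, then $\theta$ is determined up to $O(\delta/T)$ by $\Im k$. Then $k_0$ is determined up to $O(\delta)$ by $k^\sharp$ or $k^\flat$. So (b) excludes a further set of measure $O(T^{141}\delta^3)$. The number of balls met by $\Pi_T$ has integral $O(T^{141}\delta^2)=O(T^{41})$, so (c) fails on a set of measure $O(T^{-1})$. These bounds are summable over powers of $2$, and the Borel--Cantelli lemma applies.
\end{proof}

We call such rays \emph{good}. Along a good ray the peaks of an exponent may jump. We show that the jumps have little effect on $\varsigma(\tau)=|s(\tau)|/\sqrt\tau$.

\begin{prop}\label{drift}
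Fix a good ray and let $T$ be large. Let $\xi(\tau)$ be a continuous family of exponents at $k(\tau)$, for $\tau\in[\tau',\tau'']\subset[T,2T]$. Assume that $|s|\leq T^5$ and that $s$ does not change sign. Then
$$1+\varsigma(\tau'')\leq(1+T^{-1/4})(1+\varsigma(\tau')).$$
\end{prop}

\begin{proof}
(1) \emph{Motion without jumps.} With $b=k_0+a'\in\R^2$ we have
$$-(k(\tau)+a')^2/\tau=-|b|^2/\tau-2b\cdot\zeta.$$
This point moves horizontally to the right as $\tau$ grows. So the modulus of the imaginary part of its square root does not increase. If sites with the same horizontal part are resonant at times $t\leq t'$, then \eqref{free} gives
\begin{equation}\label{mono}
\varsigma(t')\leq\varsigma(t)+CT^{-1/2}.
\end{equation}

Take a fine partition $\tau'=t_0<\dots<t_n=\tau''$ and a peak $a_i$ at each $t_i$. By Lemma \ref{peaks} and compactness, we can arrange that $|a_i-a_{i-1}|\leq2r$ and that both sites are resonant at $t_i$. Call $t_i$ a \emph{jump} if $a_i'\neq a_{i-1}'$. Its \emph{direction} is the primitive lattice vector $c$ parallel to $a_i-a_{i-1}$, taken up to sign. Inequality \eqref{mono} applies between consecutive jumps, as well as before the first and after the last one.

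(2) \emph{The number of runs.} At a jump, $|\tau\omega\cdot c'+sc_3|\leq2M$. Also $|\omega\cdot c'|\geq r^{-7}/C$, since one of the vectors $\pm c'/|c'|$ lies in $\mathcal E_T$. Hence $c_3\neq0$ and
\begin{equation}\label{slope}
\frac s\tau=\sigma_c\big(1+O(r^7/T)\big),\qquad
\sigma_c=-\frac{\omega\cdot c'}{c_3},\qquad|\sigma_c|\geq r^{-8}/C.
\end{equation}
Let $t<t'$ be consecutive jumps with different directions $c,\tilde c$, and put $\vartheta=s(t')/(t'\sigma_c)$. By \eqref{mono} and \eqref{slope}, $0\leq\vartheta\leq1+O(r^8/T)$. Lemma \ref{parallel}(1) gives
$$t'|\omega\cdot c'|\,|1-\vartheta|=|\beta(t')\cdot c|>Tr^{-9}.$$
Therefore $\vartheta\leq1-r^{-11}$, and so $|\sigma_{\tilde c}|<|\sigma_c|$. Thus a direction never recurs once it has been left. The jumps fall into $O(r^3)$ runs of consecutive jumps with a common direction.

(3) \emph{The jump times in one run.} Fix a run with direction $c$. Consider the bilinear form
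$$Q(x,\tilde x)=c_3^2\,x\cdot\tilde x+(x\cdot c')(\tilde x\cdot c')$$
on $\C^2$, and write $Q(x)=Q(x,x)$. At a jump $\tau=t_i$ of the run put $p=\ka+a_i=\alpha+i\beta$. Then $|p^2|\leq2M$, and $p\cdot c=O(r^2)$ by \eqref{diff}.

We have $|\alpha|^2\leq|\beta|^2+2M$ and $|\alpha\cdot\beta|\leq M$. These give $\alpha_3=O(T)$: use the first inequality if $|s|\leq T$, and both otherwise. Since also $c_3s=O(rT)$, we get $c_3p_3=O(rT)$ and $\alpha'\cdot c'=O(rT)$. Consequently
$$Q(p')=c_3^2p^2+(p\cdot c)(p\cdot c-2c_3p_3)=O(r^3T).$$
As $p'=\alpha'+i\tau\omega$, this means
\begin{equation}\label{two}
Q(\alpha',\omega)=O(r^3),\qquad\tau^2Q(\omega)-Q(\alpha')=O(r^3T).
\end{equation}

Within the run, $\alpha'=\alpha_0+\tau\nu+jc'$ with a fixed $\alpha_0$ and $j\in\Z$. Moreover, $Q(x,c')=|c|^2x\cdot c'$ and $Q(\nu,\omega)=(\nu\cdot c')(\omega\cdot c')$. Solving the first relation in \eqref{two} for $j$, we find
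$$\alpha'=\alpha_1+\tau\nu_1+O(r^{10})\,c',\qquad\nu_1=\nu-\frac{\nu\cdot c'}{|c|^2}\,c',$$
with a fixed $\alpha_1$. Since $Q(\alpha',c')=O(r^3T)$, the second relation becomes
$$\tau^2Q(\omega)-Q(\alpha_1+\tau\nu_1)=O(r^{13}T).$$
Now $Q(\omega)=c_3^2+(\omega\cdot c')^2$ and $Q(\nu_1)=c_3^2\big(1-(\nu\cdot c')^2/|c|^2\big)$. The left side is therefore a quadratic polynomial in $\tau$ with leading coefficient at least $r^{-14}/C$. So the jumps of the run lie in at most two disjoint intervals of length at most $r^{14}T^{1/2}$.

(4) By \eqref{slope}, from the first to the last of these jumps in one such interval, $\varsigma$ changes by a factor $1+O(r^{14}T^{-1/2})$. There are $O(r^3)$ such stretches, and \eqref{mono} applies on those in between. Since $r^{17}T^{-1/2}=o(T^{-1/4})$, the result follows.
\end{proof}

\subsection{Loops around a threshold}

We recall some facts on Hill's equation \cite{Eastham}. Suppose that $E\in\C$ is not a periodic or antiperiodic eigenvalue of $\cH$. Then $\cH\varphi=E\varphi$ has two distinct Floquet exponents $\pm\mu(E)\in\C/\varpi\Z$. A closed path avoiding these eigenvalues interchanges $\pm\mu$ exactly when the sum of its winding numbers around the endpoints of $\sigma(\cH)$ is odd. We then call the path \emph{odd} for that crystal, and otherwise \emph{even}.

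\begin{prop}\label{loop}
Fix a good ray, $a'\in\Lambda'$, and a closed polygon $\gamma\subset\C$ which avoids the periodic and antiperiodic eigenvalues of $\cH_\pm$. For large $T$ there is a closed path of generic points, based at $k(T)$, such that for each crystal:
\begin{enumerate}
\item along the path, $|s|$ changes by at most $C\sqrt T$ on any family of exponents with $|s|\leq T^{9/10}$;
\item every exponent at $k(T)$ with $|s|\leq T^{3/5}$ and label different from $a'$ returns to itself;
\item at most two exponents at $k(T)$ with $|s|\leq T^{3/5}$ have label $a'$. Each returns to itself if $\gamma$ is even, and is carried to the other one if $\gamma$ is odd.
\end{enumerate}
\end{prop}

\begin{proof}
On $\Pi_T$ we use the coordinate $E=-(k+a')^2$. It is affine, because $(k+a')^\flat$ is a constant of modulus $2T+O(1)$. By Lemma \ref{rays}(c), the traces of the balls $\mathcal B_T$ are covered by disjoint discs whose radii, in this coordinate, add up to $O(T^{-7})$. Hence a translate $\gamma_T$ of $\gamma$ by $o(1)$ avoids these discs and the countable set $\cZ\cap\Pi_T$.

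On $\gamma_T$ we have $(k+a')^\sharp=O(1/T)$, so $\gamma_T$ lies at a bounded distance from $k(T)$ in $\C^2$. By Lemma \ref{rays}(b), we can pass from $k(T)$ to the exterior of the discs without meeting a ball. So we can join $k(T)$ to $\gamma_T$ within $\Pi_T$, staying at a bounded distance from $k(T)$ and avoiding the balls and $\cZ$. Our path follows this arc, goes around $\gamma_T$, and returns along the arc. It is $T$-admissible by Lemma \ref{rays}(a).

Along the path a label $b'$ is constant and $O(T)$. Thus $(k+b')^2$ changes by $O(T)$, and (1) follows from \eqref{free}. It remains to study the exponents with $|s|\leq2T^{3/5}$ on $\gamma_T$. We use the following identity. If $H(k,\xi_0)\psi=0$, $H(k,\xi_1)^\top\tilde\psi=0$ and $\xi_0\neq\xi_1$, then subtraction gives
\begin{equation}\label{orth}
\sum_{c\in\Lambda}(\xi_0+\xi_1+2c_3)\,\psi(c)\tilde\psi(c)=0.
\end{equation}
Unit kernel vectors satisfy $\sum_c|f_c\psi(c)|^2\leq M^2$. Together with Proposition \ref{local}, this shows that the sites farther than $2r$ from a peak contribute $O(T^{-\infty})$ to \eqref{orth}.

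Suppose that the label is $b'\neq a'$, and let $b$ be a peak. On $\gamma_T$ we have $|(k+b')^\sharp|\geq|b'-a'|/2$. Also $|(k+b')^\flat|\geq T/2$ if $|b'-a'|\leq T$, and otherwise we use Lemma \ref{rays}(d). In both cases $|(k+b')^2|\geq T^{9/10}/C$, so that
$$|\xi+b_3|\geq T^{9/20}/C.$$
By \eqref{diff} and Lemma \ref{peaks}(3), $|f_{b+c}|\geq T^{2/5}$ for all short $c$. Hence $b$ is the only peak, and it is constant along $\gamma_T$. Up to a phase, all unit kernel vectors of $H$ and $H^\top$ differ by $O(T^{-2/5})$ from the basis vector at $b$.

Along $\gamma_T$ the number $(k+b')^2$ changes by $O(1)$. So the initial and final values $\xi_0,\xi_1$ of the exponent differ by $o(1)$. The sum in \eqref{orth} then has modulus $(2+o(1))|\xi_0+b_3|$, which is not zero. Therefore $\xi_1=\xi_0$, and (2) is proved.

Now let the label be $a'$. Fix a site $a$ over $a'$, and take $|\Re\xi|\leq\varpi$. Then $\xi$ and the peaks are bounded. By Lemma \ref{peaks}(3), unit kernel vectors $\psi$ of $H$ and $\tilde\psi$ of $H^\top$ have norm $O(T^{-9/10})$ off the column $c'=a'$. On the column, $f_c=(\xi+c_3)^2-E$. Hence the functions
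$$\varphi(y)=\sum_{c'=a'}\psi(c)e^{i(\xi+c_3)y},\qquad
\tilde\varphi(y)=\sum_{c'=a'}\tilde\psi(c)e^{-i(\xi+c_3)y}$$
are bounded in $H^2_{\rm loc}(\R)$ and solve $(\cH-E)\varphi=0$ up to $o(1)$. As $T\to\infty$, their limit points in $H^1_{\rm loc}$ are non-zero Floquet solutions with opposite exponents. So, uniformly on $\gamma_T$, the class of $\xi+a_3$ is within $o(1)$ of one of the two separated points $\pm\mu(E)$.

Suppose that for arbitrarily large $T$ two distinct exponents were close to the same one of these points. In the limit, \eqref{orth} would say that the Wronskian of $\varphi$ and $\tilde\varphi$ vanishes. This is impossible, since their Floquet exponents differ. So there is at most one exponent near each of the two points, and it follows that point around $\gamma_T$. This proves (3).
\end{proof}

\section{Absence of flat bands}\label{flat}

\subsection{Reversing a single mode}

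\begin{prop}\label{exchange}
Assume that $\la$ is not exceptional and that the crystal $(\eps_-,V_-)$ is symmetric. Let $(k^0,S_+,S_-)$ be flat, and let $\xi\in S_-$, $-\xi\notin S_-$. Let $S_-'$ arise from $S_-$ by replacing $\xi$ with $-\xi$. Then $(k^0,S_+,S_-')$ is flat. The same holds with the roles of the two crystals interchanged.
\end{prop}

\begin{proof}
We continue the list $(S_+,S_-,S_-')$. The last two selections always differ in exactly one pair $\pm\xi$. It suffices to show that $(S_+,S_-')$ is flat at the end of some such continuation, since we can then retrace the path.

The line $k^0+\C(1,i)$ contains exactly one real point $k_0$, given by $k_0^\sharp=(k^0)^\sharp$. After moving $k^0$ slightly, Lemma \ref{rays} and Fubini's theorem allow us to assume that the ray $(k_0,\theta)$ is good for almost all $\theta$. We apply Proposition \ref{soft} on this line. The angles for which $m_*\geq T^4$ on all of $k([T,2T])$ have measure $O(T^{-1}\log T)$, and this is summable. So there is a good ray with the following property. For every large power of two $T_1$, the list can be continued to some $k(\tau_1)$, $\tau_1\in[T_1,2T_1]$, with $m<T_1^4$.

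Fix $T_1$ so that Proposition \ref{drift} applies for all $T\geq T_1$ and $\prod_{T\geq T_1}(1+T^{-1/4})\leq2$. We continue from $k(\tau_1)$ along the ray. Follow a misplaced exponent backwards until it is real or $\tau=\tau_1$. There $\varsigma\leq T_1^{7/2}$. Proposition \ref{drift} now gives
\begin{equation}\label{bound}
|s(\tau)|\leq2(1+T_1^{7/2})\sqrt\tau.
\end{equation}
Its hypothesis $|s|\leq T^5$ holds by continuity, because the right side of \eqref{bound} is smaller than $T^5$ on $[T,2T]$. The continuation thus exists for all $\tau\geq\tau_1$.

The distinguished exponents $\pm\xi$ also obey \eqref{bound}, since each is real or misplaced for one of $S_-$, $S_-'$. For large $\tau$ they therefore have a common label $a'$, which does not depend on $\tau$.

As $\la$ is not exceptional, the sets of endpoints of $\sigma(\cH_-)$ and $\sigma(\cH_+)$ differ. If some endpoint belongs only to $\sigma(\cH_-)$, let $\gamma$ encircle just this one. Otherwise let $\gamma$ encircle one common endpoint and one which belongs only to $\sigma(\cH_+)$. In both cases $\gamma$ is odd for $\cH_-$ and even for $\cH_+$.

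Take $T$ large, and continue $(S_+,S_-)$ from $k(T)$ along the path of Proposition \ref{loop}. By part (1) of that proposition, the misplaced exponents satisfy $|s|\leq C\sqrt T<T^{3/5}$ throughout. So the continuation exists, and it does not alter the selections in $|s|>T^{3/5}$. By parts (2) and (3) it interchanges $\pm\xi$ and fixes all other exponents with $|s|\leq T^{3/5}$. It therefore carries $(S_+,S_-)$ to $(S_+,S_-')$, which is consequently flat.
\end{proof}

\subsection{Main result}

We can now rule out flat bands.

\begin{theorem}\label{noflat}
Assume (H) or (J). If $\la$ is not exceptional, then $K(\la)$ is a null set.
\end{theorem}

\begin{proof}
Otherwise there is a generic $k\in K(\la)$ to which Lemma \ref{start} applies.

\emph{Case (H).} Let $S_+$ consist of the exponents with $\Im\xi>0$, and $S_-$ of those with $\Im\xi\geq0$. Then $(k,S_+,S_-)$ is flat. Let $\mathcal N$ be the finite-dimensional space of solutions of \eqref{eq} obtained from $\ker\cA$. The contour for $S_+$ can be taken as $[0,\varpi]+i\rho$ with a small $\rho>0$. So these solutions and their gradients decay exponentially as $y\to+\infty$.

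For $y<-R$ write $u=\sum_{a'}u_{a'}(y)e^{ia'\cdot x}$, and put $\varkappa_{a'}^2=|k+a'|^2+q_-$. The exponents of the vacuum are the classes of $\pm i\varkappa_{a'}$. They are all distinct, as $k$ is generic. Evaluating \eqref{green} by residues shows that $u_{a'}$ is a combination of those $e^{i\xi y}$, $\xi=\pm i\varkappa_{a'}$, for which $\xi\notin S_-$. For $u\in\mathcal N$ this means that $u_{a'}=0$ if $\varkappa_{a'}^2<0$, and
$$u_{a'}(y)=A_{a'}(u)\,e^{\varkappa_{a'}y}\quad\hbox{if }\varkappa_{a'}>0.$$
By unique continuation for $-\Delta+q$ with bounded $q$ (see \cite{RS}), the functionals $A_{a'}$ separate the points of $\mathcal N$. Choose a finite set $I$ such that $(A_{a'})_{a'\in I}$ maps $\mathcal N$ isomorphically onto $\C^I$.

Using Proposition \ref{exchange}, we replace $i\varkappa_{a'}$ by $-i\varkappa_{a'}$ in $S_-$ for each $a'\in I$. The result is flat, and so it yields a solution $\tilde u\neq0$ of \eqref{eq}. This solution decays as $y\to+\infty$. For $y<-R$ its modes with $a'\notin I$ have the same form as before, while $\tilde u_{a'}=\tilde A_{a'}e^{-\varkappa_{a'}y}$ for $a'\in I$.

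Since $k$ and $q$ are real, for every $u\in\mathcal N$ the mean over $x$ of
$$\overline{\tilde u}\,\partial_yu-u\,\partial_y\overline{\tilde u}$$
is independent of $y$. It vanishes at $+\infty$. Evaluating it for $y<-R$ gives
$$\sum_{a'\in I}\varkappa_{a'}A_{a'}(u)\overline{\tilde A_{a'}}=0\qquad\hbox{for all }u\in\mathcal N.$$
By the choice of $I$, all $\tilde A_{a'}$ vanish. Hence $\tilde u\in H^2(\Omega)$, and so $\tilde u\in\mathcal N$ by the proof of Lemma \ref{start}. But $A_{a'}(\tilde u)=0$ for all $a'\in I$. Thus $\tilde u=0$, a contradiction.

\emph{Case (J).} Choose $S_\pm$ without misplaced exponents so that they contain exactly one member of each pair $\pm\xi$. This property is preserved under continuation. Apply Proposition \ref{soft} on a complex line through $k$ and a Thomas point. As the Thomas points form an open set, we reach a flat pair of selections at a generic Thomas point. By Proposition \ref{exchange}, we may replace their finitely many elements in the lower half-plane by their negatives. After this no exponent is real or misplaced. A non-zero element of $\ker\cA$ then extends to a solution of \eqref{eq} in $H^2(\Omega)$, which is impossible at a Thomas point.
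\end{proof}

\begin{theorem}\label{main}
Assume (H) or (J). Then $L$ has no singular continuous spectrum, and every eigenvalue of $L$ is exceptional. In particular, the spectrum is purely absolutely continuous for:
\begin{enumerate}
\item the Schr\"odinger operator $-\Delta+V$ in case (H), if $\bar V_+\not\equiv V_-$;
\item the Helmholtz operator $-\eps^{-1}\Delta$ in case (H), if $\bar\eps_+\not\equiv\eps_-$;
\item either operator in case (J), if the mean values of $V_+$ and $V_-$, respectively of $\eps_+$ and $\eps_-$, are different.
\end{enumerate}
\end{theorem}

\begin{proof}
The first statement combines Theorems \ref{nosc} and \ref{noflat}. In the listed cases, Lemma \ref{exc} shows that the Schr\"odinger operator has no exceptional values. For the Helmholtz operator only $\la=0$ is exceptional. This is not an eigenvalue, as there are no non-zero harmonic functions in $L^2(\R^3)$.
\end{proof}

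\begin{remark}
\begin{enumerate}
\item The simplest example is a sharply cut crystal: $V=V_+$ for $y>0$ and $V=0$ for $y<0$. Its spectrum is purely absolutely continuous whenever $V_+$ has non-zero mean. The cut may be along any lattice plane. Periodic steps, reconstructions and adsorbed layers are covered by passing to a sublattice of $\Gamma'$.
\item The dimension matters in Proposition \ref{loop}. In the plane the thresholds $(k+a')^2=\mathrm{const}$ are isolated points, and they cannot be moved to a region where the crystal is close to its average.
\item We do not decide whether an exceptional value can be an eigenvalue. For a Schr\"odinger half-crystal this leaves exactly the case $\bar V_+\equiv V_-$. For two crystals satisfying neither (H) nor (J) we obtain only Theorem \ref{nosc}. The surface layer may be discontinuous, but smoothness of the crystals is used in Proposition \ref{local}.
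\end{enumerate}
\end{remark}

\end{document}
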